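\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}
\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ini}{\operatorname{in}}

\begin{document}

\title{Whitehead doubles that are not topologically slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a five-component link whose linking numbers vanish and whose triple linking numbers are all non-zero. We prove that no untwisted Whitehead double of $L$ is topologically slice, even in a rational homology ball. No assumption is made on the fundamental group of the slice complement. In particular there are good boundary links that are not slice, so Freedman's theorem on knots with trivial Alexander module does not extend to links.

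The proof has two parts. First, any slice complement has a finite cover which can be cut along many disjoint hypersurfaces, in a pattern prescribed on a large part of the boundary. Second, such a system of hypersurfaces admits an arbiter: one side of each can be selected so that three selected sides never meet the boundary in a link with non-zero triple linking number. The second part builds on the Chern--Simons potentials recently used to disprove the disk embedding conjecture.
\end{abstract}

\maketitle

\section{Introduction.} Fix a link $L\subset S^3$ with $n$ components, all of whose pairwise linking numbers vanish.

\begin{definition}
A {\em Whitehead double} $\Wh(L)$ is obtained by replacing each component of $L$ with its untwisted Whitehead double; the signs of the clasps are arbitrary. A link is {\em topologically slice} if its components bound disjoint locally flat disks in $D^4$. It is {\em freely slice} if, in addition, the fundamental group of the complement of the disks is freely generated by meridians.
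\end{definition}

The model case is $n=1$. The Whitehead double of a knot has trivial Alexander module, so it is freely slice by a theorem of Freedman \cite[11.7B]{FQ}. For every $n$ the link $\Wh(L)$ has the corresponding algebraic property. It is a {\em good boundary link}: its group maps onto the free group $F$ of rank $n$, taking a set of meridians to a basis, with perfect kernel. Four-dimensional topological surgery for all fundamental groups is equivalent to the assertion that good boundary links are freely slice \cite[Chapter 12]{FQ}. Free slices have been found for several families \cite{F88, FT, CKP}, and in the smooth category there are obstructions \cite{Levine}.

The search for a topological obstruction has concentrated on free slices. The complement of a free slice maps to a wedge of circles, so it can be cut along disjoint hypersurfaces. This leads to the $A$-$B$ slice problem \cite{F86}. It also leads to the proposal of Freedman and Krushkal \cite{FK} that an obstruction should be an {\em arbiter}: a rule selecting one side of each hypersurface, such that the Borromean rings never bound three disjoint selected sides. The examples of \cite{K, FK2} show how delicate such a rule has to be. In 2026 OpenAI \cite{O1, O2} disproved the disk embedding conjecture by studying the Chern--Simons potentials of the hypersurfaces, and the same method gives three-manifolds with no filling of a prescribed homotopy type \cite{O3}. In these arguments, too, the four-manifold being cut is homotopy equivalent to a graph.

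A general slice complement comes with no such map to a graph, and to our knowledge it has remained open whether every good boundary link is topologically slice. We answer this question. Write $\bar\mu(ijk)$ for Milnor's triple linking numbers \cite{Milnor} of $L$.

\begin{theorem}\label{main}\sl
Suppose that every sublink of $L$ with at least $n/2$ components contains three components with non-zero triple linking number. Then $\Wh(L)$ is not topologically slice. More generally, the zero-framed surgery on $\Wh(L)$ does not bound a compact oriented topological $4$-manifold with the rational homology of a wedge of $n$ circles.
\end{theorem}

For example, start with the five-component unlink and band sum a copy of the Borromean rings into each of its ten triples of components. No Whitehead double of the resulting link is slice. The zero-framed surgery on it has a $\Z[F]$-homology equivalence to $\#_5\, S^1\times S^2$, and yet the two manifolds are not topologically rational homology cobordant. Thus four-dimensional surgery fails even if one asks only for the correct rational homology and allows the fundamental group to change. The theorem does not cover the Whitehead double of the Borromean rings themselves. For that link our method excludes only those slices whose complements map to a wedge of circles; see the remarks in section \ref{sec:arbiters}.

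The first ingredient of the proof, proposition \ref{cover}, produces hypersurfaces when the fundamental group is arbitrary. We start from Kielak's algebraic version \cite{Kielak} of Agol's virtual fibering argument \cite{Agol}. From it we construct a finite cover of the slice complement which retracts onto a graph of large average valence in its boundary, while keeping control of twisted homology.

The second ingredient, proposition \ref{arbiter}, provides an arbiter for the resulting hypersurfaces. Its outline is due to \cite{O1, O2, O3}: attach a potential to each hypersurface, find a formal submanifold on which the sum of the potentials vanishes, reduce to characteristic $p$, and use truncated differential forms to assign each edge of a graph to one of its endpoints. Our hypersurfaces have many boundary tori, over most of which we have no control, and the pieces of the boundary contribute a non-zero potential of their own. We deal with both difficulties by degenerating lattices in twisted de Rham cohomology. No result of \cite{O1, O2, O3} is assumed below.

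Section \ref{sec:arbiters} states the two propositions and deduces theorem \ref{main}. The finite cover is built in section \ref{sec:cover}. Section \ref{sec:algebra} establishes an algebraic obstruction in characteristic $p$, and section \ref{sec:potentials} applies it to hypersurfaces.

\section{Arbiters on graphs.}\label{sec:arbiters}

\subsection{The zero-framed surgery.}\label{sec:M}
Let $M$ be the zero-framed surgery on $\Wh(L)$. Let $V$ be the exterior of $L\cup L'$, where $L'=(l_i')$ is an untwisted parallel copy of $L=(l_i)$. Zero-framed surgery on the Whitehead curve in a solid torus gives the boundary of a kinky handle, minus its attaching region. This manifold is (pair of pants)$\,\times S^1$ with two boundary tori glued so that their circle factors meet once, and the circle factor is the longitude of the solid torus. Hence $M$ is obtained from $V$ by identifying the boundary tori of $l_i$ and $l_i'$ to a single torus $T_i$, for each $i$, in such a way that
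\begin{equation}\label{basis}
\text{the longitudes of $l_i$ and $l'_i$ form a basis of $H_1(T_i)$.}
\end{equation}
(Compare \cite{F86}.) All longitudes are null-homologous in $V$.

Let $\Theta\subset M$ be a wedge of $n$ circles, based in $V$, whose $i$th circle crosses $T_i$ once and misses the other tori. Put $F=\pi_1\Theta$. Collapsing $V$ to the vertex and a collar of each $T_i$ to an edge gives a map $M\to\Theta$. For a covering $\Theta'\to\Theta$ denote by $M(\Theta')\supset\Theta'$ the induced covering of $M$. It contains one copy of $V$ for each vertex and one torus for each edge. An edge of $\Theta'$ has {\em color} $i$ if it covers the $i$th circle. By (\ref{basis}) and the Mayer--Vietoris sequence, $H_1(M(\Theta'),\Theta')=0$. Taking $\Theta'$ to be the tree shows that the kernel of $\pi_1M\to F$ is perfect.

\begin{definition}
An {\em arbiter} on a subgraph $\Theta_0\subset\Theta'$ is a choice of one of the two ends of each edge of $\Theta_0$, called the {\em winning} end, such that no vertex has three winning ends of distinct colors $i,j,k$ with $\bar\mu(ijk)\neq0$.
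\end{definition}

This is a combinatorial counterpart of the duality and Bing doubling axioms of \cite{FK}.

\begin{proposition}\label{arbiter}\sl
Let $\Theta'$ be a finite, possibly disconnected, covering of $\Theta$, and let $W$ be a compact connected oriented topological $4$-manifold with boundary $M(\Theta')$. Let $f\co W\to\Gamma$ be a map to a finite graph which takes a subgraph $\Theta_0\subset\Theta'$ isomorphically onto a subgraph of $\Gamma$. Suppose that $H^2(W,\Theta';f^*{\mathcal L})=0$ for some rank one complex local system ${\mathcal L}$ on $\Gamma$. Then $\Theta_0$ admits an arbiter.
\end{proposition}

\begin{proposition}\label{cover}\sl
Let $X$ be a finite CW complex containing a wedge $\Theta$ of $n\geq2$ circles, with $H_*(X,\Theta;\Q)=0$. Then there are a connected finite cover $X'$, a connected subgraph $\Theta_0$ of the preimage $\Theta'$ of $\Theta$, and a map $f\co X'\to\Theta_0\vee S^1$ such that

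(1) $f$ is the identity on $\Theta_0$,

(2) $\Theta_0$ has more than $n-1$ times as many edges as vertices,

(3) $H^*(X',\Theta';f^*{\mathcal L})=0$ for some rank one complex local system $\mathcal L$,

(4) perfect subgroups of $\pi_1X$ act trivially on the fiber of $X'\to X$.
\end{proposition}

These two statements are proved in the remaining sections. Granting them, the theorem follows by counting.

\subsection{Proof of theorem \ref{main}.}
The exterior of slice disks for $\Wh(L)$ in a rational homology ball has boundary $M$ and the rational homology of a wedge of $n$ circles. Suppose that $W$ is any compact oriented manifold with these two properties. By duality $H_1(M;\Q)\to H_1(W;\Q)$ is injective, hence bijective, and so $H_*(W,\Theta;\Q)=0$. A compact manifold has the homotopy type of a finite complex, so proposition \ref{cover} provides a finite cover $W'$. By (4), its boundary is $M(\Theta')$. By (1), (3) and proposition \ref{arbiter}, the graph $\Theta_0$ admits an arbiter.

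There are as many winning ends as edges, so by (2) some vertex has at least $n$ winning ends. A vertex has at most two ends of each color. Therefore at least $n/2$ colors win at this vertex. Three of them have non-zero triple linking number, a contradiction. \qed

\medskip
{\bf Remarks.}\\
{\bf 1.} Suppose only that some $\bar\mu(ijk)$ is non-zero. Then $\Theta$ itself has no arbiter, since every color wins at its single vertex. Proposition \ref{arbiter}, with $\mathcal L$ trivial, shows that $\pi_1M\to F$ cannot extend over the fundamental group of a slice complement for $\Wh(L)$. This applies to the Borromean rings.

{\bf 2.} For the Borromean rings every bipartite cover of $\Theta$ does admit an arbiter: let color $1$ win at the even vertices and color $2$ at the odd ones. This is why the passage to finite covers requires a link with more components.

\section{Retractions of finite covers.}\label{sec:cover}

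This section proves proposition \ref{cover}. We may assume that $X$ has one vertex.

\subsection{Virtual fibering.}
Choose a prime $q$ with $H_*(X,\Theta;\F_q)=0$. By Stallings' theorem \cite{St65}, $F\to\pi_1X$ induces an isomorphism of pro-$q$ completions. Denote this free pro-$q$ group by $\widehat F$. Let $G\subset \widehat F$ be the image of $\pi_1X$, and let $\widetilde X$ be the regular cover with group $G$. All our covers will be quotients of $\widetilde X$. Since $G$ has no non-trivial perfect subgroups, (4) will hold. For an open subgroup $U\subset\widehat F$, the corresponding cover of $\Theta$ is connected, and both $F\cap U$ and $G\cap U$ have pro-$q$ completion $U$.

Let $U_0=\widehat F$, let $U_{i+1}$ be the Frattini subgroup of $U_i$, and put $G_i=G\cap U_i$. These are normal subgroups of finite index with trivial intersection. The map $G_i\to G_i/G_{i+1}$ factors through the torsion-free abelian group $U_i^{ab}$. In other words, $(G_i)$ is a RFRS chain in the sense of \cite{Agol}. Let $C_*$ be the rational chain complex of $\widetilde X$ relative to the preimage of $\Theta$. The module $\F_q[G/G_i]$ is filtered by trivial modules, so the $G_i$-cover of $(X,\Theta)$ is acyclic over $\F_q$, and hence over $\Q$. By L\"uck's approximation theorem \cite{Luck}, all $L^2$-Betti numbers of $C_*$ vanish.

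We use the following theorem of Kielak \cite[Theorem 5.2 and its proof]{Kielak}. {\sl Let $G$ be a finitely generated group with a RFRS chain $(G_i)$, and let $C_*$ be a finite free $\Q G$-complex with vanishing $L^2$-Betti numbers. If $G\neq1$, there are a term $H=G_i$ and an epimorphism $\psi\co H\to\Z$ such that $C_*$ becomes acyclic over the Novikov rings of both $(H,\psi)$ and $(H,-\psi)$.} The Novikov ring of $(H,\psi)$ consists of the rational formal sums of elements of $H$ with finitely many terms below any given value of $\psi$.

Fix such $H$ and $\psi$, and put $N=\ker\psi$. If $H'\subset H$ has finite index, then $\Q[H'\backslash H](\!(s)\!)$ is a module over the Novikov ring, with $h$ acting by $s^{\psi(h)}h$. Consequently, for the cover $X'$ associated to $H'$ and any transcendental $\kappa\in\C$,
\begin{equation}\label{acyclic}
H^*(X',\Theta';\C_{\kappa^\psi})=0,
\end{equation}
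where the local system has monodromy $h\mapsto\kappa^{\psi(h)}$.

\subsection{The structure of the kernel.}
Let $(X_H,\Theta_H)$ be the cover associated to $H$, and put $\nu=-\chi(\Theta_H)$. Collapse a maximal tree of $\Theta_H$, together with its lifts. Then $X_H$ has one vertex, $\nu+1$ {\em $\Theta$-edges}, and some {\em extra} edges. The vertices of $\widetilde X$ are the elements of $H$, and we regard $\psi$ as height. The vertices of the infinite cyclic cover $N\backslash\widetilde X$ are the integers. Since $H_1(\Theta_H;\Q)\to H_1(H;\Q)$ is onto, some $\Theta$-edge changes height.

Let $z$ be an extra edge of $\widetilde X$. Modulo $\Theta$-edges, $z$ bounds a Novikov $2$-chain. Truncating this chain gives a finite $1$-cycle consisting of $z$, of $\Theta$-edges, and of extra edges lying strictly above $z$. So the endpoints of $z$ are joined by a path of edges of the last two kinds. The same holds with ``below'' in place of ``above''. Choose these paths equivariantly. Also choose $\tau\in H$ with $\psi(\tau)=1$ and an edge path from $1$ to $\tau$. Let $c$ bound the variation of height along each of these paths.

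For integers $a<b$ let $\Theta[a,b]\subset N\backslash\widetilde X$ consist of the vertices in $[a-c,b+c]$ and the $\Theta$-edges between them. Let $X[a,b]$ be its union with the extra edges having both endpoints in $[a,b]$. We always take $b-a$ large. Then $X[a,b]$ is connected: translates of the path from $1$ to $\tau$ connect the vertices in $[a+c,b-c]$, and $\Theta$-edges join the other vertices to these. Let $A[a,b]\subset N$ be the image of $\pi_1X[a,b]$. To fix it within its conjugacy class, take the stabilizer of that component of the preimage in $\widetilde X$ which contains the vertices $\tau^j$, $a+c\leq j\leq b-c$. These groups increase with the interval and exhaust $N$, and $A[a+1,b+1]=\tau A[a,b]\tau^{-1}$.

If $[a,b]\subset[a',b']$ then
$$\pi_1\big(X[a,b]\cup\Theta[a',b']\big)=\pi_1X[a,b]*\Lambda,$$
where $\Lambda$ is free of rank $\nu(b'-a'-b+a)$.

\begin{lemma}\label{free product}\sl
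There is an integer $\ell$ such that $A[a,b]*\Lambda\to A[a',b']$ is an isomorphism whenever $b-a\geq\ell$.
\end{lemma}

{\em Proof.} An extra edge of $X[a,b+1]$ that is not in $X[a,b]$ can be replaced by one of the chosen paths, lying in $X[a,b]\cup\Theta[a,b+1]$, without changing the endpoints of its lifts to $\widetilde X$. The same is true at the lower end. By induction the map is onto.

The closure $\overline A[a,b]\subset\widehat F$ is a free pro-$q$ group \cite[Corollary 7.7.5]{RZ}. Its rank $d(b-a)$ is finite, and we have just seen that $d(j+1)\leq d(j)+\nu$. For large $m$ the graph $\Theta[a,b]$ embeds in the $q^m$-fold cyclic cover of $\Theta_H$. The first $\F_q$-homology of that cover is the Frattini quotient of an open subgroup containing $\overline A[a,b]$, and the image of $\overline A[a,b]$ in it contains $H_1(\Theta[a,b];\F_q)$. Therefore $d(b-a)\geq-\chi(\Theta[a,b])$. It follows that the non-increasing sequence of integers $d(j)-\nu j$ is bounded below, so it is constant for $j\geq\ell$, for some $\ell$.

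Now let $b-a\geq\ell$. The free pro-$q$ product of $\overline A[a,b]$ with the completion of $\Lambda$ maps onto $\overline A[a',b']$. Both groups are free pro-$q$ of the same finite rank, so this map is an isomorphism. The abstract free product of two pro-$q$ groups embeds in their free pro-$q$ product \cite[Proposition 9.1.8]{RZ}, and injectivity follows. \qed

\medskip
In particular $A[a,b+1]=A[a,b]*_{A[b-\ell,b]}A[b-\ell,b+1]$. Thus $N$ is the amalgamated product of the groups $A[j,j+\ell+1]$, $j\in\Z$, along the groups $A[j,j+\ell]$.

\subsection{The retraction.}\label{sec:retraction}
Let $r$ be the number of generators of $A[0,\ell]$. For large $h$ put
$$A=A[0,h],\qquad A^-=A[0,\ell],\qquad A^+=A[h-\ell,h].$$
Restore the collapsed trees. Let $\mathcal G$ be the graph obtained from $X[0,\ell]\cup\Theta[0,h]$ by crushing $X[0,\ell]$ to a point. Lemma \ref{free product} gives an epimorphism $\theta\co A\to\pi_1{\mathcal G}$ with $\theta(A^-)=1$. Represent the subgroup $\theta(A^+)$ by an immersion $\Sigma\to\mathcal G$ of a finite connected graph \cite{St83}. Then $b_1(\Sigma)\leq r$, whatever the value of $h$.

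The graph $\Theta_H$ has $n$ times as many edges as vertices. So for any sufficiently long interval, $\Theta[a,b]$ has a component with more than $n-1$ times as many edges as vertices. Take $h$ so large that $\mathcal G$ contains $r+1$ disjoint such components, away from the crushed point. The preimage in $\Sigma$ of one of them, say $\Theta_*$, is a forest.

By M. Hall's theorem \cite{St83} there is a finite regular cover $\widehat{\mathcal G}\to\mathcal G$ in which every elevation of $\Sigma$ is embedded. (An elevation is a component of the pullback.) Let $\Theta_0\subset\widehat{\mathcal G}$ be a component of the preimage of $\Theta_*$. It satisfies (2), and it meets each elevation of $\Sigma$ in a forest.

We now apply the completion and retraction of Haglund and Wise \cite{HW}, in the form given by Shepherd \cite{Shepherd}. Define a finite cover of $\widehat{\mathcal G}$, together with a map $\rho$ from it to $\Theta_0$, as follows. Its vertices are the pairs $(v,y)$ of vertices of $\widehat{\mathcal G}$ and $\Theta_0$, and $\rho(v,y)=y$. Let $e$ be an edge from $v$ to $v'$. If $e\subset\Theta_0$ and $y$ is an endpoint of $e$, the lift of $e$ at $(v,y)$ ends at $(v',y')$, where $y'$ is the other endpoint of $e$, and $\rho$ maps it onto $e$. (If $e$ is a loop, $\rho$ preserves its orientation.) In all other cases the lift ends at $(v',y)$ and $\rho$ collapses it.

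The vertices $(y,y)$ span a copy of $\Theta_0$ on which $\rho$ is the identity. This copy is a component of the preimage of $\Theta_*$. Let ${\mathcal G}'$ be the component of the cover containing it. Each elevation of $\Sigma$ to ${\mathcal G}'$ is mapped by $\rho$ to a point or into one of the forests above. Therefore, for $A'=\theta^{-1}(\pi_1{\mathcal G}')$,
\begin{equation}\label{kills}
\rho_*\theta\co A'\to\pi_1\Theta_0\ \text{ is trivial on }A'\cap gA^{\pm}g^{-1}\text{ for all }g\in A.
\end{equation}

\subsection{Closing up.}
We claim that the action of $A$ on $\Omega=A/A'$ extends to $H_m=\psi^{-1}(m\Z)$ for arbitrarily large $m$. Form a finite directed graph whose vertices are the actions of $A[0,\ell]$ on $\Omega$ and whose edges are the actions of $A[0,\ell+1]$. An edge runs from its restriction to $A[0,\ell]$ to its restriction to $A[1,\ell+1]=\tau A[0,\ell]\tau^{-1}$. By lemma \ref{free product}, each vertex has exactly $(|\Omega|!)^\nu$ incoming edges and the same number of outgoing ones. In such a graph every directed path extends to a closed one, which can be repeated as often as we wish. The action of $A$ is a directed path. A closed extension of length $m$ defines an action of the amalgam $N$, invariant under conjugation by $\tau^m$. Letting $\tau^m$ act trivially proves the claim.

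Let $H'\subset H_m$ be the stabilizer of the base point of $\Omega$, and let $X'$ be the associated cover. For large $m$ the graph $\Theta_*$ embeds in the cover associated to $H_m$, and $\Theta_0$ is a component of its preimage in $X'$. The group $H_m$ is the fundamental group of a cycle of groups, with vertex groups $A$ and $A[h-\ell,m+\ell]$ and edge groups $A^\pm$. So $H'$ is the fundamental group of a finite graph of groups. One vertex group is $A'$, and its incident edge groups are among those in (\ref{kills}).

Define $H'\to\pi_1\Theta_0*\Z$ to be $\rho_*\theta$ on $A'$, trivial on the other vertex groups, and equal to $\psi$, with values in the factor $\Z$, on the stable letters. By (\ref{kills}) this is a homomorphism. It restricts to the identity on $\pi_1\Theta_0$, and its projection to $\Z$ is $\psi$. Realize it by a map $f\co X'\to\Theta_0\vee S^1$ satisfying (1). Property (3) is (\ref{acyclic}). This proves proposition \ref{cover}. \qed

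\section{An obstruction in characteristic $p$.}\label{sec:algebra}

Let $k$ be a field of characteristic $p>2$, and let $\g=\mathfrak{sl}_2(k)$ with its trace form $\langle\, ,\rangle$. We assume that $\g$ has an orthonormal basis, and use it for coordinates. The maximal ideal of any power series ring is denoted by $\m$.

Consider a finite set of {\em walls} $e$, each with a finite set of {\em marks}. A mark $j$ has two $\g$-valued variables $t_j$ and $x_j$, called its {\em sides}, and an auxiliary $\g$-valued variable $y_j$. Write $t_e,x_e,y_e$ for the tuples belonging to a wall, and $t,x,y$ for the tuples belonging to all walls. Some marks are {\em active}, at most one on each wall. Each wall also has a constant $\kappa_e\in k^*$, a tuple of scalar variables $\xi_e$, and a power series $S_e(\xi_e,t_e)\in\m^2$. Finally let $B(t,x)=Q+B_3+\dots$ be a power series in $\m^2$, with quadratic part $Q$ and cubic part $B_3$. Put
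\begin{equation}\label{Phi}
\Phi=\sum_e\Big(S_e(\xi_e^+,t_e)-S_e(\xi_e^-,y_e)+\langle x_e,y_e\rangle\Big)+B(t,x),
\end{equation}
a series in $(\xi^+,\xi^-,y,t,x)$, and consider the linear subspace
$$\Delta=\{t=x=0,\ \ \xi_e^+=\kappa_e\xi_e^-\text{ for all }e\}.$$

\begin{proposition}\label{algebra}\sl
Assume the following.

(a) For each active mark $j$, lying on a wall $e$, there is a $\g$-valued series $\mu(x_e,t_e)\equiv[x_j,t_j]$ mod $\m^3$ such that the components of $\mu(\partial_tS_e,t_e)$ lie in the ideal $(\partial_\xi S_e)$.

(b) The marks are partitioned into linearly ordered chains, each active mark being a chain by itself. The form $Q$ is a sum of terms $\pm\langle z,z'\rangle$, one for each pair of consecutive marks, where $z$ and $z'$ are sides of these two marks. No side occurs twice.

(c) $\Phi$ vanishes on a smooth formal subscheme $\mathcal N$ through the origin whose tangent space is complementary to $\Delta$.

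Then one can select a side of each active mark so that no monomial of $B_3$ involves three different selected sides.
\end{proposition}

\subsection{Lattices.}
From now on set the $p$th power of every scalar variable equal to zero. The resulting truncated rings do not depend on the choice of coordinates, and partial derivatives act on them. In one variable the de Rham cohomology has basis $1$, $z^{p-1}dz$. The {\em integral} of a form is the coefficient of $\prod z_i^{p-1}dz_i$; it vanishes on exact forms.

Let $O=k[[\hbar]]$. For $S\in\m^2$ there is a unique element $e^{S/\hbar}$ of the truncated ring over $k(\!(\hbar)\!)$ with constant term $1$ and differential $e^{S/\hbar}dS/\hbar$. It is unique because only constants have zero differential. For existence, multiply the sums $\sum_{i<p}(u/\hbar)^i/i!$ over the terms $u$ of $S$, and note that $u^{p-1}du=0$ for a monomial $u$ of degree at least two. By uniqueness, these exponentials turn sums into products and commute with substitutions.

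Given $S(\xi,t)\in\m^2$, let $\Omega$ be the complex of forms in $\xi$, with $t$ as a parameter. Its cohomology is ${\mathcal H}[t]$, the truncated polynomials in $t$ with coefficients in a finite-dimensional graded $k$-space $\mathcal H$. Define the $O$-lattice
$$E(S)\subset{\mathcal H}[t]\otimes k(\!(\hbar)\!)$$
to consist of the classes with a closed representative in $e^{S/\hbar}\,\Omega[[\hbar]]$. If $S$ and $S'$ have no variables in common, then
\begin{equation}\label{kunneth}
E(S+S')=E(S)\otimes_OE(S').
\end{equation}
Indeed $\bigoplus_i\hbar^{-i}e^{S/\hbar}\,\Omega^i[[\hbar]]$ is a complex of free $O$-modules. Its $i$th cohomology modulo torsion is $\hbar^{-i}$ times the degree $i$ part of $E(S)$, so the K\"unneth theorem gives (\ref{kunneth}).

For each wall put
$$E_e^+=E\big(S_e(\xi,t)\big),\qquad E_e^-=E\big(\langle x,y\rangle-S_e(\xi,y)\big).$$
In the second lattice the forms are in $(\xi,y)$ and the parameter is $x$. Denote the two coefficient spaces by ${\mathcal H}_e^\pm$. Pair ${\mathcal H}^+_e[t]$ with ${\mathcal H}_e^-[x]$ by
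\begin{equation}\label{pairing}
\big(v\,a(t),\ w\,b(x)\big)=\big(b(\hbar\partial_t)a\big)(0)\int_{\xi,y}v(\kappa_e\xi)\wedge w(\xi,y).
\end{equation}

\begin{lemma}\label{lattices}\sl
(1) The pairing of $E_e^+$ with $E_e^-$ takes values in $O$.

(2) For $\mu$ as in (a), the components of $\hbar^{-1}\mu(\hbar\partial_t,t)$ preserve $E_e^+$, and those of $\hbar^{-1}\mu(x,\hbar\partial_x)$ preserve $E_e^-$. Here derivatives are written to the right.

(3) There is a class $\gamma\in\bigotimes_e({\mathcal H}_e^+\otimes{\mathcal H}_e^-)$ on which the product of the pairings is non-zero, such that $e^{-B/\hbar}\gamma\in\bigotimes_e(E_e^+\otimes E_e^-)$.
\end{lemma}

Tensor products of graded objects follow the usual sign rule.

\medskip
{\em Proof.} (1) The substitution $\xi\mapsto\kappa_e\xi$ acts on each degree of ${\mathcal H}_e^+$ by a non-zero scalar, so we may take $\kappa_e=1$. Take representatives $e^{S/\hbar}a$ and $e^{(\langle x,y\rangle-S)/\hbar}b$, where $a$ and $b$ have coefficients in $O$. When $x$ is replaced by $\hbar\partial_t$, the factor $e^{\langle x,y\rangle/\hbar}$ turns evaluation at $t=0$ into evaluation at $t=y$, by Taylor's formula. Up to sign, the pairing is therefore the integral of
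$$e^{-S(\xi,y)/\hbar}\Big[b(\xi,y,\hbar\partial_t)\,e^{S(\xi,t)/\hbar}a\Big]_{t=y}
=\Big[b(\xi,y,\hbar\partial_t+\partial_tS)\,a\Big]_{t=y}.$$
This has coefficients in $O$.

(2) Let $\mu$ now denote one component, and let $\varphi=e^{S/\hbar}a$ be closed, with $a\in\Omega[[\hbar]]$. By (a) there is a vector field $v$ in the $\xi$-directions with $v(S)=\mu(\partial_tS,t)$. The closed forms $\mu(\hbar\partial_t,t)\varphi$ and $\hbar L_v\varphi$ are both congruent to $v(S)\varphi$ modulo $\hbar\,e^{S/\hbar}\Omega[[\hbar]]$. The second one is exact by Cartan's formula. So their difference, divided by $\hbar$, is a representative of $\hbar^{-1}\mu(\hbar\partial_t,t)[\varphi]$ of the required kind. The same argument applies to $E^-_e$, because $\mu(x,y)$ lies in the ideal generated by $\partial_\xi S(\xi,y)$ and $x-\partial_yS(\xi,y)$.

(3) Let $g_1,\dots,g_s$ be equations for $\mathcal N$ with independent linear parts, and consider the form $\tilde\gamma=\bigwedge_ig_i^{p-1}dg_i$. It is closed with respect to all the variables. Hence the class $\gamma$ obtained by setting $dt=dx=0$ is killed by $\partial_t$ and $\partial_x$, and so is independent of $(t,x)$. The product of the pairings takes $\gamma$ to $\pm\int_\Delta\tilde\gamma$. This is non-zero because the $g_i$ restrict to coordinates on $\Delta$. Finally $g_i\tilde\gamma=0$, and $e^{\Phi/\hbar}-1\in(g_1,\dots,g_s)$ by (c). Therefore $e^{-B/\hbar}\tilde\gamma=e^{(\Phi-B)/\hbar}\tilde\gamma$. Now apply (\ref{kunneth}). \qed

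\subsection{Degeneration.}
Give $t$ and $x$ weight $1$, give $\hbar$ weight $2$, and give the spaces ${\mathcal H}^\pm_e$ weight $0$. For one of our lattices $E$, let $\ini E$ be the span of the lowest weight terms of its elements. This is a finitely generated graded free $k[\hbar]$-module. A homogeneous basis of $\ini E$ lifts to an $O$-basis of $E$. Using such bases, one sees that $\ini(E\otimes E')=\ini E\otimes\ini E'$. The pairing (\ref{pairing}) preserves weight, so on $\ini E_e^+\times\ini E_e^-$ it takes values in $k[\hbar]$.

The operators in lemma \ref{lattices}(2) have lowest terms of weight zero, and these terms preserve $\ini E_e^\pm$. They are the vector fields of the adjoint action of $\g$ on the single variable $t_j$, respectively $x_j$. We call them {\em rotations} of that side.

Suppose that some monomial of $B_3$ involves sides $z_1,z_2,z_3$ of three different active marks. No non-zero linear form on $\g$ is invariant. So there are rotations $R_i$ of $z_i$ such that $\sigma=R_1R_2R_3B_3$ is a non-zero trilinear form in $z_1,z_2,z_3$. Apply the three corresponding operators of lemma \ref{lattices}(2) to
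$$e^{-B/\hbar}\gamma=\big(1-B_3/\hbar+\text{terms of weight}\geq2\big)\,\gamma',\qquad\gamma'=e^{-Q/\hbar}\gamma.$$
The three operators act on different tensor factors. By (b), $\gamma'$ does not involve the active sides, so each $R_i$ kills $\gamma'$. The terms coming from $1\cdot\gamma'$ therefore have weight at least $3$, and the lowest term of the result is $-\sigma\gamma'/\hbar$, of weight $1$. Thus
\begin{equation}\label{pole}
\hbar^{-1}\sigma(z_1,z_2,z_3)\,\gamma'\ \in\ \bigotimes_e\big(\ini E_e^+\otimes\ini E_e^-\big).
\end{equation}

\subsection{Proof of proposition \ref{algebra}.}
Consider one wall, and omit the index $e$. Let $N^+\subset{\mathcal H}^+[t][\hbar^{\pm1}]$ and $N^-\subset{\mathcal H}^-[x][\hbar^{\pm1}]$ consist of the elements not involving an active side. Put $E_0=N^+\cap\ini E^+$. If the wall has an active mark $j$, let $t_j^a$ and $x_j^a$ be the coordinates of its sides, and put
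$$E_1=\{v\in N^+:\ v\,t_j^a\in\ini E^+\text{ for }a=1,2,3\}.$$
Both $E_0$ and $E_1$ are free over $k[\hbar]$ and become $N^+$ when $\hbar$ is inverted. So there are a basis $v_i$ of $E_0$ and integers $\epsilon_i$ such that the elements $\hbar^{-\epsilon_i}v_i$ form a basis of $E_1$. If there is no active mark, take any basis of $E_0$. In either case choose each $v_i$ within a single cohomological degree, and let $v_i^*$ be the dual basis. We record three integrality statements, in which $v,u_a\in N^+$ and $w,w_a\in N^-$.

\smallskip
(i) If $v\in\ini E^+$ and $w\in\ini E^-$, then $v_i^*(v)$ and $(v_i,w)$ lie in $k[\hbar]$.

(ii) If $\sum_au_at_j^a\in\ini E^+$, then $v_i^*(u_a)\in\hbar^{-\epsilon_i}k[\hbar]$.

(iii) If $\sum_aw_ax_j^a\in\ini E^-$, then $(v_i,w_a)\in\hbar^{\epsilon_i-1}k[\hbar]$.

\smallskip
Statement (i) is clear. For (ii), the adjoint representation is absolutely irreducible, so the rotations generate all endomorphisms of the space of linear forms in $t_j$. Hence each $u_a$ lies in $E_1$. For (iii), pair the given element with $\hbar^{-\epsilon_i}v_it^a_j\in\ini E^+$.

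Choose one index $i_e$ for each wall, and write $I=(i_e)$. Let $c_I\in k[\hbar^{\pm1}]$ be the value on $\gamma'$ of the functional $\bigotimes_e\big(v_{i_e}^*\otimes(v_{i_e},\,\cdot\,)\big)$. With appropriate signs, $\sum_I\pm c_I$ is the value of the product of the pairings on $\gamma'=e^{-Q/\hbar}\gamma$. A monomial of $e^{-Q/\hbar}$ contributes to this value only if it has equal degrees in the two sides of every mark. The first mark of a chain has a side that does not occur in $Q$. Proceeding along each chain, we see that only the constant monomial contributes. By lemma \ref{lattices}(3) the sum is therefore a non-zero element of $k$. So we can fix $I$ with
$$c_I\notin\hbar\,k[\hbar].$$

For the active mark $j$ of a wall $e$, select $t_j$ if $\epsilon_{i_e}\leq0$, and select $x_j$ if $\epsilon_{i_e}\geq1$. Suppose that a monomial of $B_3$ involves three selected sides $z_1,z_2,z_3$. The element (\ref{pole}) is linear in each of these sides and constant in all other active sides. These conditions define direct summands of the modules $\ini E_e^\pm$, so the element lies in the tensor product of those summands. Extract the coefficient of a monomial occurring in $\sigma$, and apply the functional defining $c_I$. By (i)--(iii) and the rule of selection, this operation is a tensor product of $k[\hbar]$-valued functionals on the summands. Hence $c_I/\hbar\in k[\hbar]$, a contradiction. \qed

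\section{Potentials of hypersurfaces.}\label{sec:potentials}

We now prove proposition \ref{arbiter}. We construct the data of proposition \ref{algebra} over $\C$, with $\g=\mathfrak{sl}_2(\C)$, and then reduce modulo a prime.

\subsection{Walls and marks.}\label{sec:walls}
A homomorphism to a free group kills perfect subgroups. By section \ref{sec:M} we may therefore assume that $f|_{\partial W}$ is the collapse $M(\Theta')\to\Theta'$, followed by a map which takes edges to edge paths and is the given map on $\Theta_0$. The complement of an interior point of $W$ is smoothable \cite[8.2]{FQ}. Make $f$ constant near this point, with value a vertex, and transverse to the midpoints of the edges $e$ of $\Gamma$. The preimages $Y_e$ of the midpoints are the {\em walls}. They are disjoint compact smooth two-sided $3$-manifolds, not necessarily connected. Let $Y$ be their union. Cutting $W$ and $\partial W$ along $Y$ gives manifolds $C$ and $P$, with
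$$\partial C=Y^+\cup P\cup-Y^-.$$

The {\em marks} of $Y_e$ are its boundary components. Each is parallel to the torus of an edge of $\Theta'$ and meets $\Theta'$ in one point. The marks along one edge form a {\em chain}, and consecutive marks cobound a component $T^2\times I$ of $P$. The other components of $P$ are unions of copies of $V$. An edge of $\Theta_0$ carries exactly one mark, which we call {\em active}. Different active marks lie on different walls.

Attach arcs to $\Theta'$, each by one endpoint, running into the interior of $W$ transversely to $Y$, until the resulting graph meets every component of $Y$ and of $C$. For any of the pieces $K$ above, let $\Theta_K$ be its intersection with this graph, and abbreviate $H^i(K,\Theta_K;\g)$ to $H^i_K$. The hypothesis on $\mathcal L$ and the Mayer--Vietoris sequence give
\begin{equation}\label{MV}
\begin{aligned}
i_+^*-\kappa\, i_-^*&\co H^1_C\to H^1_Y&&\text{is surjective,}\\
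(i_+^*,i_-^*)&\co H^2_C\to H^2_Y\oplus H^2_Y&&\text{is injective.}
\end{aligned}
\end{equation}
Here $\kappa$ acts on the cohomology of $Y_e$ by the transition constant $\kappa_e\in\C^*$ of $\mathcal L$.

Each side of a mark faces one end of its edge in $\Theta'$. Assign to this side the longitude of the copy of $V$ at the {\em opposite} end. By (\ref{basis}), in the copy of $V$ which the side faces, this curve is homologous to a meridian, up to sign. Let $t_j$ and $x_j$ be the values of a $\g$-valued cohomology class on the curves of the positive and the negative side of the mark $j$. The orientations of the curves will be fixed below. A class in $H^1_P$ has boundary values $(x^+,t^+)$ on $\partial Y^+$ and $(x^-,t^-)$ on $\partial Y^-$. From (\ref{basis}) and the Mayer--Vietoris sequence we obtain:

\smallskip
$(*)$ {\sl The values $(t^+,x^-)$ are linear coordinates on $H^1_P$, one $\g$-valued coordinate for each side. The remaining boundary value at a side is zero if the side adjoins a copy of $V$. If the side adjoins $T^2\times I$, it is the coordinate of the other boundary torus, up to sign.}

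\smallskip
Proceeding along each chain, we also see that a class in $H^1_P$ satisfying $(x^+,t^+)=\kappa(x^-,t^-)$ is zero.

\subsection{Chern--Weil forms.}
For $K$ a mark, a wall, $P$ or $C$, consider the affine scheme
$$\Rep K=\operatorname{Hom}\big(\pi_1(K/\Theta_K),SL_2\big).$$
We refer to the trivial representation as the origin. The tangent space there is $H^1_K$. The obstruction to lifting a representation across a small extension of local rings lies in $H^2_K$, and it is natural in $K$; compare \cite{GM}.

A finite list of generators embeds $\Rep K$ in a power $U_K$ of $SL_2$, with ideal $J_K$. For a mark use its two curves. For a larger piece use a list containing the lists of its boundary pieces. Restriction then extends to compatible projections between the varieties $U_K$. Let $Z_e$ be the product of the $U_K$ over the marks of $Y_e$.

Let $R$ be the coordinate ring of $U_K$, and write $J=J_K$. The universal representation gives a flat $SL_2$-bundle on $K$. Using a partition of unity, regard it as a rank two projective module over $C^\infty(K)\otimes R/J$ with trivialized determinant. Projective modules lift across nilpotent extensions, uniquely up to isomorphism, and they admit connections. So the bundle lifts to $\varprojlim_i C^\infty(K)\otimes R/J^i$, and it has an $SL_2$-connection, in the directions of both $K$ and $U_K$, whose $K$-component reduces to the given flat connection modulo $J$. These choices can be extended from a collar of $\partial K$ by means of a cutoff function. Make them first on the marks, then on the walls and on $P$, and then on $C$. Near the point removed from $C$ take the product connection.

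Let $\mathcal F$ be the curvature. Its component of degree two along $K$ vanishes modulo $J$. Integrating $\frac12\tr({\mathcal F}\wedge{\mathcal F})$ over the pieces gives elements of the $J$-adically completed algebraic de Rham complexes. These are a closed $2$-form $\omega_e$ on $Z_e$, one-forms $\alpha_e\in J_{Y_e}\Omega^1$ and $\alpha_P\in J_P\Omega^1$, and a function $\beta\in J_C^2$. With suitable sign conventions, Stokes' theorem gives
\begin{equation}\label{stokes}
d\alpha_e=-\omega_e,\qquad d\alpha_P=\sum_e(\omega_e^+-\omega_e^-),\qquad d\beta=\alpha_P+\sum_e(\alpha_e^+-\alpha_e^-).
\end{equation}
Pullbacks are understood, and the superscripts refer to $Y^\pm$. At the origin $\omega_e$ is the cup product form. Orient the curves so that it equals $\sum_j\langle dx_j\wedge dt_j\rangle$.

\subsection{Algebraic primitives.}
We use the following comparison theorem \cite[Theorem IV.1.1]{Hartshorne}, \cite{BH}. {\sl The algebraic de Rham complex of a smooth complex affine variety, completed along a closed subscheme, computes the singular cohomology of the subscheme. The isomorphism is given by integration over semialgebraic chains.}

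Let $I_e$ be the ideal of the scheme-theoretic image of $\Rep Y_e$ in $Z_e$. By (\ref{stokes}), $\omega_e$ pulls back to zero on every smooth variety mapping to $\Rep Y_e$. Hence it vanishes on the smooth locus of the reduced image. By resolution of singularities it vanishes on every stratum of the image, so its periods there are zero. Therefore $\omega_e=d\lambda_e$ in the $I_e$-adic completion. Subtracting a closed form, we may assume that the periods of $\lambda_e$ on the image vanish as well.

The form $\alpha_e+\lambda_e$ is then closed and has zero periods on $\Rep Y_e$, so it equals $ds_e$. In the same way $\alpha_P-\sum(\lambda_e^+-\lambda_e^-)=ds_P$ in the completion of $U_P$ along $J_P+\sum(I_e^++I_e^-)$. Normalize these functions to vanish at the origin. By (\ref{stokes}), $s_P+\sum(s_e^+-s_e^-)=\beta$ in the completed local ring of $U_C$.

Now replace $\lambda_e$, $s_e$ and $s_P$ by regular forms and functions congruent to them modulo the fourth powers of the respective ideals. Put $J'_P=J_P+(\sum I_e^++\sum I_e^-)^3$; this ideal pulls back into $J_C$. At the origin we have
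\begin{equation}\label{potentials}
\begin{gathered}
ds_e\equiv\lambda_e+\alpha_e\ \bmod J_{Y_e}^3,\qquad ds_P\equiv\sum(\lambda_e^--\lambda_e^+)\ \bmod J_P',\\
s_P+\sum(s_e^+-s_e^-)\in J_C^2 .
\end{gathered}
\end{equation}

From here on we work in formal neighborhoods of the origin. Call a power series {\em tame} if its coefficients lie in a finitely generated subring of $\C$. Regular functions on $U_K$ are tame in coordinates given by matrix entries. Tame series are closed under differentiation, composition, Weierstrass division and the implicit function theorem, since each of these operations inverts only finitely many constants. In particular they form a Noetherian local ring whose completion is the full power series ring. So an ideal membership among tame series holds with tame coefficients whenever it holds formally. All series and coordinate changes constructed below are tame.

There are coordinates $(x,t)$ on $Z_e$, with the linear parts already specified, in which $\lambda_e$ is $\langle x,dt\rangle$ plus an exact form. To see this, suppose that modulo an exact form
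$$\lambda_e=\langle x,dt\rangle+\langle a,dx\rangle+\langle b,dt\rangle,\qquad a,b\in\m^i.$$
This holds initially with $i=2$. In the coordinates $\tilde x=x+b$, $\tilde t=t-a$, the right side is $\langle\tilde x,d\tilde t\rangle+d\langle x,a\rangle+\langle b,da\rangle$. The error now has order at least $2i-1$, and the iteration converges without introducing denominators. Absorbing the exact form into $s_e$ and $s_P$, we may assume that $\lambda_e=\langle x,dt\rangle$ in (\ref{potentials}).

\subsection{The series $S_e$ and $B$.}
Consider one wall, and omit the index $e$. The image of $H^1_Y$ in $H^1(\partial Y;\g)$ is Lagrangian. As for any Lagrangian subspace, the scalar coordinates can be split into conjugate groups, $t=(t',t'')$ and $x=(x',x'')$, so that $(t',x'')$ are coordinates on it. Choose functions $u\subset J_Y$ with independent linear parts cutting out $H^1_Y$, and complete them to coordinates $(\eta,t',x'',u)$ on $U_Y$. Let $D_Y=\{u=0\}$. The ideal $J$ of $\Rep Y$ in $D_Y$ lies in $\m^2$. Put $\xi=(\eta,x'')$ and $s^\circ=s-\langle x'',t''\rangle$, and define
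$$S(\xi,t)=s^\circ(\eta,t',x'',0)+\langle x'',t''\rangle,$$
where in this formula $t''$ is a new independent variable. By (\ref{potentials}), $ds^\circ\equiv\langle x',dt'\rangle-\langle t'',dx''\rangle$ modulo $J_Y$. In particular $\partial_us^\circ\in J_Y$. Substituting for $(\xi,t)$ the functions with these names on $U_Y$, we get
\begin{equation}\label{S}
S\equiv s\ \bmod J_Y^2,\qquad\partial_\xi S\equiv0,\quad\partial_tS\equiv x\ \bmod J_Y.
\end{equation}

Similarly, choose a smooth formal subscheme $D\subset U_C$ containing $\Rep C$, with tangent space $H^1_C$. Let $J_D\subset\m^2$ be the ideal of $\Rep C$ in $D$. Restricting to $Y_e^\pm$ and forgetting $u$ gives maps $D\to D_{Y_e}$.

\begin{lemma}\label{ideals}\sl
The derivatives $\partial_\eta S$ generate $J$. Their pullbacks from the two sides of all the walls generate $J_D$.
\end{lemma}

{\em Proof.} Let $R$ be the ring of formal functions on $D_Y$. If the first assertion fails, there is an ideal $I$ with $\m J+(\partial_\eta S)\subset I\subset J$ and $\dim J/I=1$. The universal representation does not lift to $R/I$. Indeed a lift would be a section $R/J\to R/I$ of the projection. Since $J\subset\m^2$, this section would be surjective, forcing $I=J$.

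Over $R/I$, the curvature along $Y$ is a generator of $J/I$ times a closed $\g$-valued $2$-form $\phi$. Contracting the mixed component of $\mathcal F$ with a coordinate vector $\partial_\eta$ at the origin gives a closed $1$-form $a_\eta$ on $Y$ representing that tangent vector, up to sign. The vectors $\partial_\eta$ span the kernel of $H^1_Y\to H^1(\partial Y;\g)$. Near $\partial Y$ the connection is pulled back from $Z$, so the forms $a_\eta$ vanish there, and their classes span $H^1(Y,\partial Y;\g)$. In $J/I\cong\C$, (\ref{potentials}) gives
$$0=\partial_\eta S=(ds-\lambda)(\partial_\eta)=\alpha(\partial_\eta)=\pm\int_Y\tr(\phi\wedge a_\eta).$$
By Poincar\'e--Lefschetz duality $\phi$ is exact. The connection can therefore be corrected to a flat one over $R/I$. Its holonomy lifts the universal representation, a contradiction.

If the second assertion fails, choose $I\subset J_D$ in the same way, containing the pulled back derivatives. By the first assertion, the maps $D\to D_{Y_e}$ lift the restrictions to $Y^\pm$ of the universal representation of $C$ across this small extension. So the obstruction in $H^2_C$ restricts to zero on $Y^\pm$. It vanishes by (\ref{MV}), and we reach the same contradiction. \qed

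\medskip
By the lemma and (\ref{S}), the quotient of the ring of series in $(\xi,t)$ by $(\partial_\xi S)$ is the ring of $\Rep Y$ at the origin, and in it $\partial_tS=x$. The holonomy matrices $M_1,M_2$ of the two curves of a mark commute on $\Rep Y$. So $\mu=\pm(M_1M_2-M_2M_1)$, written in the coordinates $(x,t)$, satisfies hypothesis (a).

By $(*)$, the variety $U_P$ has coordinates $(t^+,x^-,u)$ with $u\subset J_P$. Let $B(t^+,x^-)$ be the restriction of $s_P-\langle x^-,t^-\rangle$ to $\{u=0\}$. As before, (\ref{potentials}) gives
\begin{equation}\label{B}
B\equiv s_P-\langle x^-,t^-\rangle\ \bmod (J'_P)^2,\qquad
\partial_tB\equiv-x^+,\quad\partial_xB\equiv-t^-\ \bmod J_P'.
\end{equation}
The linear parts of the last two congruences, together with $(*)$, give hypothesis (b).

\subsection{Hypothesis (c).}
Define $\Phi$ by (\ref{Phi}). Let $\mathcal X$ be the vector space with coordinates $(\xi^+,\xi^-,y,t,x)$, and define $\pi\co D\to\mathcal X$ by the functions $(\xi^+,\xi^-,t^-,t^+,x^-)$. Formulas (\ref{potentials})--(\ref{B}) show that $\Phi\circ\pi\in J_D^2$ and that all first derivatives of $\Phi$ pull back into $J_D$.

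Let ${\mathcal R}\subset\mathcal X$ be the radical of the quadratic part $\Phi_2$ of $\Phi$, and choose a complement ${\mathcal R}'$. By the Morse lemma with parameters, after a coordinate change tangent to the identity,
$$\Phi=\Phi_0(r)+\Phi_2(w),\qquad r\in{\mathcal R},\quad w\in{\mathcal R}',\quad\Phi_0\in\m^3.$$
The functions $w\circ\pi$ lie in $J_D\subset\m^2$. So $d\pi$ takes values in $\mathcal R$ at the origin, and the map $\pi_0=r\circ\pi$ satisfies $\Phi_0\circ\pi_0\in J_D^2$. The $\eta^\pm$-directions lie in $\mathcal R$, so $\partial_{\eta^\pm}\Phi\in(\nabla\Phi_0)+\m\cdot(w)$. By lemma \ref{ideals} and Nakayama's lemma, the entries of the vector $g=\nabla\Phi_0\circ\pi_0$ generate $J_D$.

Write $\Phi_0\circ\pi_0=g^TNg$ for a matrix $N$. For a matrix $U$ of series, Taylor's formula gives
$$\Phi_0(\pi_0+Ug)=g^T\big(N+U+U^TK(\pi_0,Ug)\,U\big)g,$$
where the matrix $K$ has no constant term because $\Phi_0\in\m^3$. By the implicit function theorem we can choose $U$ so that the bracket vanishes. The map $\pi_1=\pi_0+Ug$ then satisfies $\Phi_0\circ\pi_1=0$ and has the same linear part as $\pi$.

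What remains is linear algebra. Linearizing the equations $\nabla\Phi=0$ identifies $\mathcal R$ with the space of pairs $(v^+,v^-)\in H^1_Y\oplus H^1_Y$ whose boundary values extend over $P$. By $(*)$ and the observation following it, the kernel of
$${\mathcal R}\to H^1_Y,\qquad(v^+,v^-)\mapsto v^+-\kappa v^-,$$
consists of the pairs with zero boundary values and $\eta^+=\kappa\eta^-$. By $(*)$ again, this kernel is ${\mathcal R}\cap\Delta$. So (\ref{MV}) gives
\begin{equation}\label{span}
\operatorname{im}d\pi+({\mathcal R}\cap\Delta)={\mathcal R},\qquad{\mathcal R}/({\mathcal R}\cap\Delta)\cong H^1_Y.
\end{equation}

Let $a,b,m$ be the total numbers of scalar variables $\eta$, $x''$ and $t$. Then $\dim{\mathcal X}=2a+2b+3m$ and $\dim\Delta=a+b+m$. Also $\dim({\mathcal R}\cap\Delta)=a$ and $\dim H^1_Y=a+m$. Thus ${\mathcal R}'\cong{\mathcal X}/{\mathcal R}$ has dimension $2(b+m)$, and the image $\Delta'$ of $\Delta$ in it has half that dimension.

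A half-dimensional subspace $\Delta'$ of a non-degenerate complex quadratic space has an isotropic complement $\Lambda$. This is clear in dimension two. In higher dimensions choose an isotropic vector $v\notin\Delta'\cup\Delta'^\perp$ and apply induction to $v^\perp/v$.

The function $\Phi$ vanishes on the image of $\pi_1\times\mathrm{id}\co D\times\Lambda\to{\mathcal R}\oplus{\mathcal R}'$. By (\ref{span}), the differential of this map is onto ${\mathcal X}/\Delta$. Restrict the map to a smooth subscheme whose tangent space maps isomorphically to ${\mathcal X}/\Delta$. Its image $\mathcal N$ satisfies (c).

\subsection{The cubic term.}\label{sec:cubic}
Consider three edge ends of $\Theta_0$ at a vertex $v$, of distinct colors $i,j,k$. Let $z_1,z_2,z_3$ be the sides of the corresponding active marks that face these ends. We claim that the part of $B_3$ trilinear in these variables is
$$\pm\bar\mu(ijk)\,\langle z_1,[z_2,z_3]\rangle.$$

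Let $R=\C[\epsilon_2,\epsilon_3]/(\epsilon_2^2,\epsilon_3^2)$, and let $a_2,a_3\in\g$. The kernel of $SL_2(R)\to SL_2(\C)$ is nilpotent of class two, and its subgroup $1+\epsilon_2\epsilon_3\g$ is central. Since linking numbers vanish, the class two quotient of $\pi_1V$ is free nilpotent on the meridians. In the copy of $V$ at $v$, send the meridians at $z_2$ and $z_3$ to $1+\epsilon_2a_2$ and $1+\epsilon_3a_3$. Send all other meridians, in all copies of $V$, into $1+\epsilon_2\epsilon_3\g$. Every longitude then lands in this central subgroup, and its image does not depend on the last choices. By (\ref{basis}) these choices can be made so that the representations agree across all uncut tori. Extending trivially over the components $T^2\times I$, we obtain an $R$-point of $\Rep P$.

At this point the longitude at $z_1$ has holonomy $1\pm\bar\mu(ijk)\epsilon_2\epsilon_3[a_2,a_3]$. The sides $z_2,z_3$ lie on other walls than $z_1$. So all holonomies on the marks of the wall of $z_1$ lie in $1+\epsilon_2\epsilon_3\g$, and the coordinates $(x,t)$ of that wall agree with their linear parts. Evaluate (\ref{B}) at this point, where $J'_P$ vanishes. We find that $\partial B/\partial z_1=\pm\bar\mu(ijk)\epsilon_2\epsilon_3[a_2,a_3]$. Modulo $\epsilon_2\epsilon_3$, the variables $z_2,z_3$ equal $\pm\epsilon_2a_2$, $\pm\epsilon_3a_3$, and all other sides are zero. Since $Q$ does not involve $z_1$, the claim follows.

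\subsection{Proof of proposition \ref{arbiter}.}
Hypotheses (a)--(c) have been verified over $\C$ by finitely many identities among tame series. These series and the constants $\kappa_e$ are defined over a finitely generated subring of $\C$. Enlarge it so that it contains the entries of an orthonormal basis of $\g$. Also invert $2$, the $\kappa_e$, the non-zero integers $\bar\mu(ijk)$, and the determinant expressing the transversality of $\mathcal N$ and $\Delta$. The quotient by any maximal ideal is a finite field of odd characteristic, over which (a)--(c) still hold.

Proposition \ref{algebra} now selects a side of each active mark. For each edge of $\Theta_0$, declare the end faced by the selected side to be the winning one. By section \ref{sec:cubic}, three winning ends at one vertex with $\bar\mu(ijk)\neq0$ would give a monomial of $B_3$ involving three selected sides. There is no such monomial, so this choice is an arbiter. This proves proposition \ref{arbiter}, and with it theorem \ref{main}. \qed

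\end{document}
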